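\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{Generic spectral determination in the planar Steklov problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a smooth simply connected plane domain can be recovered from its Steklov eigenvalues. Noncongruent isospectral pairs were recently found, even among strictly convex analytic domains. We prove that such domains are exceptional. For a residual set of smooth closed curves, the enclosed domain is determined up to congruence, among all smooth bounded plane domains, by its Steklov spectrum, and even by any tail of it. No symmetry, convexity, analyticity or proximity is required of either domain. The corresponding theorem for weights on the circle confirms, in the sense of Baire category, the generic uniqueness predicted by Mal'kovich and Sharafutdinov. The proof writes the Dirichlet-to-Neumann map in terms of a Grunsky matrix and compares it with that of the disc, with errors that are small relative to each modal coupling.
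\end{abstract}

\section{Introduction}
The Steklov eigenvalues of a domain are the eigenvalues of its Dirichlet-to-Neumann map, which sends a boundary voltage to the resulting current. They also describe the vibrations of a membrane whose mass lies on its edge. How much geometry they encode is a central question in the subject \cite{GP,CGGS}. For smooth simply connected plane domains, the usual asymptotic methods give almost nothing: the eigenvalues approach those of a disc of equal perimeter faster than any power of the index \cite{Edward,GPPS}. Beyond the perimeter, all high-frequency information is contained in a rapidly decreasing remainder.

In this paper, we ask whether this remainder determines a typical domain. Uniqueness for all domains was conjectured in \cite{JS14}; see also \cite[Open Problem~6]{GP}. Hu, Shi and Tang \cite{HST} have recently disproved it, using a Sunada construction to obtain noncongruent isospectral pairs that are strictly convex, analytic and arbitrarily close to a disc. Mal'kovich and Sharafutdinov had doubted the unrestricted conjecture, and predicted instead that uniqueness holds generically \cite[after Conjecture~1.2]{MS}. That prediction is the problem addressed here. Its counterpart for closed hyperbolic surfaces is a theorem of Wolpert \cite{Wolpert}.

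The known positive results concern special shapes or weaker conclusions. The disc is determined among all smooth plane domains \cite{Weinstock,Edward,GPPS}, and so is each circular annulus \cite{JW1}. Isospectral families of simply connected domains are precompact in the smooth topology \cite{JS18}; see \cite{JW2} for the multiply connected problem. For polygons and curvilinear polygons there are generic finiteness and recovery results \cite{DGMRV,KLPPS}, which rely on the effect of corners on the leading asymptotics. To our knowledge, no simply connected domain other than the disc was known to be determined among all smooth plane domains.

We prove that a residual set of smooth simply connected domains has this property. A generic boundary contains very small, well separated packets of oscillations, with every possible profile. We show that any isospectral competitor must contain packets at the same frequencies. A packet at frequency $N$ leaves three signals in the spectrum. It splits the eigenvalue pairs near $N/2$, its second harmonic splits the pairs near $N$, and its interaction with the rest of the boundary displaces the centres of the latter pairs. For suitable profiles, these signals identify the whole domain.

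Our starting point is the method used by Alexopoulos \cite{Alex} for anomalous localised resonance. There, the impedance of a noncircular core is written as $(I-G)(I+G)^{-1}$, with $G$ a Grunsky matrix, and weighted decay of $G$ gives a comparison with the circular problem that remains accurate on very small modal scales. We apply this method to the conformal welding of the arclength parametrisation. Earlier uses of Grunsky matrices to describe boundary traces include \cite{JungLim,RSS}. Three other ingredients have familiar ancestors. The reduction to two modes is standard for Hill operators \cite{DM}, our inequality for products of eigenvalues uses conjugate harmonic test functions in the spirit of \cite{HPS}, and the residual set is built as in the theory of universal trigonometric series \cite{Kahane}.

Section~\ref{sec:problem} sets out the problem and the theorems, and Section~\ref{sec:conformal} introduces the coefficients. Section~\ref{sec:comparison} compares the spectrum with that of the disc and bounds the coefficients of a competitor. Section~\ref{sec:packets} computes the signals of a packet, from which Section~\ref{sec:proof} recovers the domain. The lemmas are proved in the appendices.

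\begin{notation}
We write $\D$ for the unit disc and $\T$ for its boundary. A sequence is \emph{rapidly decreasing} if it is $O(|n|^{-s})$ for every $s$. An \emph{envelope} is a nonnegative sequence $\omega$ on $\mathbb Z$ that decreases rapidly at $+\infty$ and grows at most polynomially at $-\infty$. Sums, shifts and convolutions of envelopes are envelopes. Every envelope is bounded by a nonincreasing one, and the letter $\omega$ denotes a nonincreasing envelope that may change from line to line. Constants and envelopes may depend on the fixed domains and packets, but not on mode indices or on the packet frequency $N$. A tilde marks quantities attached to the competitor.
\end{notation}

\section{Problem and main results}\label{sec:problem}
We describe the two forms of the inverse problem, record the classical facts on which we rely, and state the theorems.

\subsection{Problem setting}
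For a bounded connected open set $\Omega\subset\mathbb C$ with $C^\infty$ boundary, let $0=\sigma_0(\Omega)<\sigma_1(\Omega)\le\cdots$ be the eigenvalues, with multiplicity, of
\begin{equation*}
 \Delta u=0\quad\text{in }\Omega,\qquad \partial_\nu u=\sigma u\quad\text{on }\partial\Omega.
\end{equation*}
A \emph{weight} is a positive function $\mu\in C^\infty(\T)$, and its \emph{mass} is $\int_\T\mu\,d\theta$. We denote by $\sigma_j(\mu)$ the eigenvalues of
\begin{equation*}
 \Delta u=0\quad\text{in }\D,\qquad \partial_\nu u=\sigma\mu u\quad\text{on }\T.
\end{equation*}
Two weights are \emph{conformally equivalent} if a conformal or anticonformal automorphism of $\D$ carries one of the measures $\mu\,d\theta$, $\wt\mu\,d\theta$ to the other. Equivalent weights are isospectral. If $F:\D\to\Omega$ is conformal, then $\sigma_j(\Omega)=\sigma_j(|F'|)$.

Let $\mathscr P$ be the space of weights. Let $\mathscr C$ be the space of positively oriented smooth embeddings $\gamma:\T\to\mathbb C$, and let $\Omega_\gamma$ be the domain enclosed by $\gamma$. Both spaces carry the $C^\infty$ topology and are open subsets of Fr\'echet spaces. A subset is \emph{residual} if it contains a countable intersection of open dense sets. Residual sets are dense.

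\subsection{Classical asymptotics and welding}
We use the following results without proof.
\begin{enumerate}
\item[(A)] \emph{Asymptotics} \cite{Edward,GPPS}. For a weight of mass $2\pi$, the sequences $\sigma_{2k-1}-k$ and $\sigma_{2k}-k$ are rapidly decreasing. For a smooth bounded plane domain, the spectrum differs by a rapidly decreasing sequence from that of the disjoint union of discs whose perimeters are the lengths of its boundary components.
\item[(B)] \emph{Smooth welding} \cite{Kirillov,LP}. For each orientation-preserving smooth diffeomorphism $h$ of $\T$, there are unique conformal maps $\Phi$ of $\D$ and $\Psi$ of $\{|w|>1\}$ onto the two sides of a smooth Jordan curve such that $\Psi(w)=w+O(w^{-1})$ and $\Psi=\Phi\circ h$ on $\T$. They extend to diffeomorphisms up to the boundary and depend continuously on $h$ in $C^\infty$. The normalised Riemann map of a smooth Jordan domain depends continuously, in $C^\infty$, on the boundary curve.
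\end{enumerate}

\subsection{Main results}
In both theorems only one of the two objects is generic. The competitor is arbitrary.

\begin{theorem}[Generic determination of weights]\label{thm:weights}
There is a residual set of $\mu\in\mathscr P$ with the following property. If $\wt\mu\in\mathscr P$ and $\sigma_j(\wt\mu)=\sigma_j(\mu)$ for all sufficiently large $j$, then $\wt\mu$ is conformally equivalent to $\mu$.
\end{theorem}

This is the statement predicted in \cite{MS}, where the unknown is $1/\mu$, with the addition that finitely many eigenvalues may be discarded. Its geometric form is as follows.

\begin{theorem}[Generic determination of plane domains]\label{thm:domains}
There is a residual set of $\gamma\in\mathscr C$ with the following property. If $\wt\Omega$ is any bounded connected plane domain with smooth boundary and $\sigma_j(\wt\Omega)=\sigma_j(\Omega_\gamma)$ for all sufficiently large $j$, then $\wt\Omega$ is the image of $\Omega_\gamma$ under a Euclidean isometry.
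\end{theorem}

\begin{remark}[Sharpness and scope]
By \cite{HST}, neither residual set can be replaced by the whole space. Curves of positive curvature form an open subset of $\mathscr C$, so a generic such curve is also determined. The curves in our residual set are not analytic. We make no claim about genericity within the analytic class, or in a measure-theoretic sense.
\end{remark}

\section{Conformal coefficient formulation}\label{sec:conformal}
We need coordinates in which the boundary measure is uniform, so that the operator of the disc is the leading term. Conformal welding provides them.

\subsection{Welding coordinates}
For a rapidly decreasing sequence $(a_n)_{n\ge2}$, put
\begin{equation}\label{eq:psi}
 \Psi(w)=w+\sum_{n\ge2}a_nw^{1-n},\qquad
 H(x,y)=\sum_{j,k\ge1}a_{j+k}x^jy^k,\qquad\text{so that}\quad
 \frac{\Psi(w)-\Psi(v)}{w-v}=1-H(w^{-1},v^{-1}).
\end{equation}
Let $\mathscr W$ be the set of those $\Psi$ for which $1-H$ has no zero on $\overline\D^2$. Equivalently, $\Psi$ is injective with nonzero derivative on $|w|\ge1$. This is an open subset of the Fr\'echet space of rapidly decreasing sequences.

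Given a weight $\mu$, rescale it to mass $2\pi$ and define $h$ by $h^*(\mu\,d\theta)=d\theta$ and $h(1)=1$. The map $\Psi\in\mathscr W$ given by (B) is the \emph{welding map} of $\mu$. The welding map of $\gamma\in\mathscr C$ is that of $|F'|$, where $F:\D\to\Omega_\gamma$ is conformal and $F(1)=\gamma(1)$. Another choice of $F$ composes $h$ on the left with an automorphism of $\D$, and leaves $\Psi$ unchanged. The \emph{rotations} of $\Psi$ are the maps $\tau\Psi(w/\tau)$ with $|\tau|=1$, and its \emph{reflection} is $\overline{\Psi(\overline w)}$.

\begin{lemma}[Reduction to welding maps]\label{lem:welding}
The preimages in $\mathscr P$ and $\mathscr C$ of a residual subset of $\mathscr W$ are residual. Two weights of equal mass are conformally equivalent if their welding maps agree up to rotation and reflection.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:welding}.
\end{proof}

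\subsection{Grunsky matrix and boundary impedance}
For $\Psi\in\mathscr W$, define
\begin{equation}\label{eq:grunsky}
 B=-\log(1-H)=\sum_{j,k\ge1}\beta_{jk}x^jy^k,\qquad
 G_{jk}=\sqrt{jk}\,\beta_{jk},\qquad
 \GG=\begin{pmatrix}0&\overline G\\ G&0\end{pmatrix}.
\end{equation}
The Grunsky coefficients $\beta_{jk}$ are symmetric, and $\beta_{1k}=a_{k+1}$. They decrease rapidly in $j+k$ because $B$ is smooth on $\overline\D^2$. Hence $\GG$ is compact and self-adjoint on $\ell^2\oplus\ell^2$.

From now on weights have mass $2\pi$. The numbers $\sigma_j(\mu)$ are the eigenvalues of the operator $\Lambda$ defined by $\Lambda(u\circ h)=(\mu^{-1}\partial_\nu u)\circ h$ for harmonic $u$. We identify a mean-zero function in $H^{1/2}(\T)$ with a vector of $\ell^2\oplus\ell^2$ through
\begin{equation*}
 v=\sum_{j\ge1}j^{-1/2}\bigl(v_j^+w^j+v_j^-w^{-j}\bigr).
\end{equation*}
The operator $\Lambda_0$ of the disc multiplies $v_j^\pm$ by $j$, and $\frac1{2\pi}\int|v|^2\,d\theta=\langle\Lambda_0^{-1}v,v\rangle$. The next lemma is the impedance formula of \cite[Section~4.1]{Alex}, without the reflection symmetry assumed there.

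\begin{lemma}[Impedance]\label{lem:impedance}
One has $\|\GG\|<1$ and, on mean-zero functions,
$\Lambda=\Lambda_0(I-\GG)(I+\GG)^{-1}$.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:impedance}.
\end{proof}

\section{Relative comparison with the disc}\label{sec:comparison}
We describe the $k$th pair of eigenvalues by its displacement and its splitting,
\begin{equation*}
 m_k=\log\frac{\sigma_{2k-1}\sigma_{2k}}{k^2}\qquad\text{and}\qquad
 \delta_k=\log\frac{\sigma_{2k}}{\sigma_{2k-1}}.
\end{equation*}
An error of order $k^{-s}$ would swamp both quantities. We therefore measure errors against the coupling of the $k$th mode itself. Set
\begin{equation*}
 g_k=Ge_k,\qquad q_k=\langle(I-GG^*)^{-1}g_k,g_k\rangle,\qquad
 t_k=\sum_{j\ge1}(1+j)^3|\beta_{jk}|.
\end{equation*}
The sequence $(t_k)$ is rapidly decreasing, and $0\le q_k\le Ckt_k^2$.

\begin{lemma}[Two-mode comparison]\label{lem:twomode}
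For a fixed weight and all sufficiently large $k$,
\begin{equation*}
 m_k=4q_k+O(t_k^2)\qquad\text{and}\qquad
 \delta_k=4k|\beta_{kk}|+O(kt_k^2).
\end{equation*}
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:twomode}.
\end{proof}

This does not yet control a competitor, since nothing says that its error terms are smaller than its main terms. The required bound comes from an inequality with no error term.

\begin{lemma}[Products of eigenvalues]\label{lem:product}
For every weight of mass $2\pi$ and every $k\ge1$,
\begin{equation}\label{eq:product}
 2\sum_{i\le k<j}|G_{ij}|^2\le\log\frac{(k!)^2}{\sigma_1\sigma_2\cdots\sigma_{2k}}=\sum_{l>k}m_l.
\end{equation}
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:product}. The equality is a form of the determinant identity of Edward and Wu \cite{EW}.
\end{proof}

\begin{proposition}[Coefficients of a competitor]\label{prop:competitor}
Suppose that $\sigma_j(\wt\mu)=\sigma_j(\mu)$ for all large $j$. Then, for all large $n$,
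\begin{equation}\label{eq:competitor}
 |\wt a_n|\le C\sum_{p\ge-1}(p+2)\,t_{n+p}.
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:product} to $\wt\mu$ with $k=n-2$, and keep only the entry $\wt G_{1,n-1}=\sqrt{n-1}\,\wt a_n$. Since $\wt m_l=m_l$ for large $l$, Lemma~\ref{lem:twomode} for $\mu$ gives
\begin{equation*}
 2(n-1)|\wt a_n|^2\le\sum_{l\ge n-1}m_l\le C\sum_{p\ge-1}(n+p)\,t_{n+p}^2.
\end{equation*}
Use $n+p\le(p+2)(n-1)$ and take square roots.
\end{proof}

\section{Packets and their spectral signals}\label{sec:packets}
We now specify the oscillations that serve as probes. Their amplitude is
\begin{equation*}
 \eps_N=e^{-(\log N)^2}.
\end{equation*}
This is smaller than every negative power of $N$, so packets are compatible with smoothness. On the other hand, each power of $\eps_N$ dominates $e^{-N^\kappa}$ for every $\kappa>0$, so packets stand out against the contribution of the low frequencies.

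\begin{definition}[Packets]\label{def:packet}
Let $\mathcal N$ be an infinite set of even positive integers. A map $\Psi\in\mathscr W$ has a \emph{packet} along $\mathcal N$ if the limits $d_r=\lim_{N\in\mathcal N}a_{N+r}/\eps_N$ exist for all $r\in\mathbb Z$ and, for some envelope $\omega$ and all large $N\in\mathcal N$,
\begin{equation}\label{eq:packet}
 |a_{N+r}|\le\eps_N\,\omega(r)\quad(N+r>M),\qquad
 |a_{2N+r}|\le\eps_N^2\,\omega(r)\quad(r\ge-L),
\end{equation}
where $(M,L)=(N^{1/2},N/8)$. The packet is \emph{isolated} if \eqref{eq:packet} holds with $(M,L)=(N^{1/4},N/2)$. Its \emph{profile} is the distribution on $\T$ given by
\begin{equation}\label{eq:profile}
 c(w)=\sum_{r\in\mathbb Z}c_rw^{-r}=\frac1{\Psi'(w)}\sum_{r\in\mathbb Z}d_rw^{-r}.
\end{equation}
\end{definition}

The sequence $(|c_r|)$ is an envelope, so the convolution $(c*c)_r=\sum_pc_pc_{r-p}$ is defined. We shall also need an elementary nondegeneracy condition. When no $a_n$ vanishes, put
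\begin{equation}\label{eq:z}
 z_n=-\frac1{2a_n}\Bigl(2a_{n+1}+\sum_{\substack{i+j=n+1\\ i,j\ge2}}a_ia_j\Bigr),\qquad n\ge2.
\end{equation}

\begin{lemma}[Generic maps carry every profile]\label{lem:generic}
There is a residual set $\mathscr R\subset\mathscr W$ such that, for every $\Psi\in\mathscr R$:
\begin{enumerate}
\item every $c\in C^\infty(\T)$ is the profile of an isolated packet of $\Psi$;
\item no $a_n$ vanishes, and the points $0,z_2,z_3$ are not collinear.
\end{enumerate}
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:generic}.
\end{proof}

Since all smooth profiles occur, we may choose the profile in terms of $\Psi$ itself. The next two lemmas describe the Grunsky matrix in the presence of a packet.

\begin{lemma}[Column bounds]\label{lem:columns}
Suppose that \eqref{eq:packet} holds with either choice of $(M,L)$. Then, for some envelope and all large $N\in\mathcal N$,
\begin{equation*}
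 t_{N+r}\le\eps_N\,\omega(r)\quad(N+r\ge M^2/4),\qquad
 t_{2N+r}\le\eps_N^2\,\omega(r)\quad(r\ge-L/2).
\end{equation*}
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:columns}.
\end{proof}

\begin{lemma}[Limits of the Grunsky matrix]\label{lem:limits}
Let $\Psi$ have a packet with profile $c$ along $\mathcal N$. For each fixed $r\in\mathbb Z$, as $N\to\infty$ in $\mathcal N$,
\begin{align}
 \eps_N^{-1}\beta_{jk}&\to c_r&&\text{if }j+k=N+r,\ |j-k|\le1,\label{eq:first}\\
 N^{-1}\eps_N^{-2}\beta_{jk}&\to\tfrac12(c*c)_r&&\text{if }j+k=2N+r,\ |j-k|\le1,\label{eq:second}\\
 N^{-1/2}\eps_N^{-1}g_{N+r}&\to U(r)&&\text{in }\ell^2,\label{eq:edge}
\end{align}
where
\begin{equation}\label{eq:U}
 U_j(r)=\sqrt j\,\Bigl(c_{r+j}-\sum_{k\ge1}k\beta_{jk}c_{r-k}\Bigr).
\end{equation}
Moreover, $U_1(r)=d_{r+1}$.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:limits}.
\end{proof}

The first two limits see only the profile. The third sees the geometry: for smooth $c$, the vector $U(r)$ vanishes exactly when $w^rc$ is the trace, through $\Psi$, of a holomorphic function inside $\Psi(\T)$. Put
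\begin{equation*}
 Q(r)=\langle(I-GG^*)^{-1}U(r),U(r)\rangle,\qquad\text{so that}\qquad
 \|U(r)\|^2\le Q(r)\le C\|U(r)\|^2.
\end{equation*}
The \emph{standing hypotheses} are now that $\mu$ and $\wt\mu$ have mass $2\pi$, that their eigenvalues agree for all large indices, and that the welding map $\Psi$ of $\mu$ lies in $\mathscr R$.

\begin{proposition}[Matching profiles]\label{prop:match}
Under the standing hypotheses, let $c\in C^\infty(\T)$. There is a set $\mathcal N$ along which $\Psi$ has a packet with profile $c$ and $\wt\Psi$ has a packet with some profile $\wt c$. For all $r\in\mathbb Z$,
\begin{equation}\label{eq:match}
 \wt Q(r)=Q(r),\qquad |\wt c_{2r}|=|c_{2r}|,\qquad
 |(\wt c*\wt c)_{2r}|=|(c*c)_{2r}|.
\end{equation}
\end{proposition}
\begin{proof}
Take an isolated packet of $\Psi$ with profile $c$. By Lemma~\ref{lem:columns}, $t_{N+r}\le\eps_N\omega(r)$ for $N+r\ge N^{1/2}/4$, and $t_{2N+r}\le\eps_N^2\omega(r)$ for $r\ge-N/4$. The sum in \eqref{eq:competitor} is a convolution with an envelope. Hence $(\wt a_n)$ satisfies \eqref{eq:packet} with $(M,L)=(N^{1/2},N/8)$. A diagonal subsequence makes $\wt a_{N+r}/\eps_N$ converge for every $r$.

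For either map, Lemma~\ref{lem:columns} gives $t_{N+r}=O(\eps_N)$ and $t_{N/2+r}=O(\eps_NN^C)$ when $r$ is fixed. Lemmas~\ref{lem:twomode} and~\ref{lem:limits} then yield
\begin{equation*}
 \frac{m_{N+r}}{4N\eps_N^2}\to Q(r),\qquad
 \frac{\delta_{N/2+r}}{2N\eps_N}\to|c_{2r}|,\qquad
 \frac{\delta_{N+r}}{2N^2\eps_N^2}\to|(c*c)_{2r}|,
\end{equation*}
and the same limits with tildes. The left-hand sides agree for the two weights.
\end{proof}

We call such a $\wt c$ a \emph{matching profile} for $c$. By \eqref{eq:match}, $U(r)=0$ implies $\wt U(r)=0$.

\section{Proof of generic determination}\label{sec:proof}
The splittings give the moduli of only half the coefficients of a matching profile, and none of their phases. We recover the missing information in two steps, after checking that matching profiles are functions.

\subsection{Recovery of the odd coefficients}
\begin{lemma}[Square integrability]\label{lem:L2}
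Under the standing hypotheses, every matching profile belongs to $L^2(\T)$.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:L2}.
\end{proof}

The first probes are traces of Faber polynomials of high degree, which are close to monomials. The second harmonic controls the square of the unobserved half of a matching profile, and a square root can then be extracted. This forces the matching profile to come from the corresponding Faber polynomial of the competitor.

\begin{lemma}[Entries next to the diagonal]\label{lem:odd}
Under the standing hypotheses, $|\wt\beta_{n,n+1}|=|\beta_{n,n+1}|$ for all large $n$. Consequently, every smooth $c$ and every matching profile $\wt c$ satisfy
\begin{equation}\label{eq:all}
 |\wt c_r|=|c_r|\qquad\text{and}\qquad|(\wt c*\wt c)_r|=|(c*c)_r|\qquad\text{for all }r\in\mathbb Z.
\end{equation}
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:odd}.
\end{proof}

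\subsection{Recovery of the phases}
The second probes are the translates $\Psi+\lambda$. Their squares measure the distances from $\lambda$ to the points $z_n$. These distances locate the points up to a rotation or reflection of the plane, which is precisely the ambiguity allowed in Lemma~\ref{lem:welding}.

\begin{lemma}[Identification of the welding map]\label{lem:phases}
Under the standing hypotheses, $\wt\Psi$ and $\Psi$ agree up to rotation and reflection.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{pf:phases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
By Lemmas~\ref{lem:welding} and~\ref{lem:generic}, the weights whose welding map lies in $\mathscr R$ form a residual set. Let $\mu$ be one of them, and let $\wt\mu$ have the same eigenvalues for large indices. By (A), the masses agree, and we rescale both to $2\pi$. Lemmas~\ref{lem:phases} and~\ref{lem:welding} give conformal equivalence.
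\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
The curves whose welding map lies in $\mathscr R$ also form a residual set. Let $\gamma$ be one of them, and dilate both domains so that $\gamma$ has length $2\pi$. The large eigenvalues of $\wt\Omega$ then approach the integers, with exactly two near each integer. By (A), a boundary component of length $l$ contributes two eigenvalues near each large multiple of $2\pi/l$. Thus $2\pi/l$ is an integer. Two components would give four eigenvalues near the common multiples of the corresponding integers. Hence $\wt\Omega$ has one boundary component and is simply connected.

By the preceding proof, the weights of the two Riemann maps are conformally equivalent. There is therefore a conformal map $f$ from $\Omega_\gamma$ onto $\wt\Omega$, or onto its mirror image, with $|f'|=1$ on the boundary. The harmonic function $\log|f'|$ vanishes identically, so $f$ is a rigid motion.
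\end{proof}

\appendix
\section{Proofs of Section~\ref{sec:conformal}}
\subsection{Proof of Lemma~\ref{lem:welding}}\label{pf:welding}
\begin{proof}
Both maps into $\mathscr W$ are continuous by (B). To show that they pull dense sets back to dense sets, it suffices to lift convergent sequences.

Let $\mu$, of mass $2\pi$ after rescaling, have welding $\Psi=\Phi\circ h$, and let $\Psi_n\to\Psi$ in $\mathscr W$. For large $n$, let $\Phi_n$ map $\D$ conformally onto the interior of $\Psi_n(\T)$, with $\Phi_n(0)=\Phi(0)$ and $\Phi_n(1)=\Psi_n(1)$. By (B), $h_n=\Phi_n^{-1}\circ\Psi_n\to h$. The weights defined by $h_n^*(\mu_n\,d\theta)=d\theta$ tend to $\mu$ and have welding maps $\Psi_n$.

Now suppose that $\mu=|F'|$ comes from $\gamma$. Let $f_n$ be holomorphic in $\D$, with $f_n(0)$ real and $\operatorname{Re}f_n=\log(\mu_n/\mu)$ on $\T$. Then $f_n\to0$ in $C^\infty(\overline\D)$. The primitives $F_n$ of $F'e^{f_n}$ with $F_n(0)=F(0)$ tend to $F$, so they are embeddings of $\overline\D$ for large $n$. The curves $F_n\circ F^{-1}\circ\gamma$ tend to $\gamma$ and have welding maps $\Psi_n$. This proves the first assertion.

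For the second, the hypothesis says that $\wt\Psi=O\circ\Psi\circ O^{-1}$ for a linear isometry $O$ of the plane. Then $T=\wt\Phi^{-1}\circ O\circ\Phi$ is a conformal or anticonformal automorphism of $\D$, and $T\circ h=\wt h\circ O$. Since $O$ preserves the measure $d\theta$, the map $T$ carries $\mu\,d\theta$ to $\wt\mu\,d\theta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:impedance}}\label{pf:impedance}
\begin{proof}
The Faber polynomials are defined by $\log\bigl((\Psi(v)-z)/v\bigr)=-\sum_{k\ge1}k^{-1}\mathcal F_k(z)v^{-k}$ for large $v$. Setting $z=\Psi(w)$ and using \eqref{eq:psi} and \eqref{eq:grunsky} gives
\begin{equation*}
 \mathcal F_k(\Psi(w))=w^k+\sum_{j\ge1}k\beta_{jk}w^{-j}.
\end{equation*}
Thus $k^{-1/2}\mathcal F_k\circ\Psi$ has coordinates $(e_k,Ge_k)$, and its complex conjugate has coordinates $(\overline Ge_k,e_k)$. On $\T$ we have $\mathcal F_k\circ\Psi=(\mathcal F_k\circ\Phi)\circ h$, with $\mathcal F_k\circ\Phi$ holomorphic in $\D$. By the Cauchy--Riemann equations, $\Lambda$ acts as $-i\partial_\theta$ on this function and as $i\partial_\theta$ on its conjugate. Hence
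\begin{equation}\label{eq:intertwine}
 \Lambda(I+\GG)\xi=\Lambda_0(I-\GG)\xi
\end{equation}
for finitely supported $\xi$. Continuity of $\Lambda:H^{1/2}\to H^{-1/2}$ extends this to all $\xi\in\ell^2\oplus\ell^2$. For $v=(I+\GG)\xi$, it follows that
\begin{equation}\label{eq:energy}
 \frac1{2\pi}\int_\T(\Lambda v)\,\overline v\,d\theta=\langle(I-\GG^2)\xi,\xi\rangle.
\end{equation}
The left-hand side is a Dirichlet energy, and is positive unless $v=0$. So $\|\GG\|\le1$, and $1$ is not an eigenvalue of $\GG$. Conjugation by $\operatorname{diag}(I,-I)$ changes $\GG$ into $-\GG$, so $-1$ is not an eigenvalue either. Compactness gives $\|\GG\|<1$, and \eqref{eq:intertwine} gives the formula.
\end{proof}

\section{Proofs of Section~\ref{sec:comparison}}
\subsection{Proof of Lemma~\ref{lem:twomode}}\label{pf:twomode}
\begin{proof}
For $\sigma>0$, put $Z=(\sigma-\Lambda_0)(\sigma+\Lambda_0)^{-1}$. By \eqref{eq:intertwine}, the function $(I+\GG)\xi$ lies in $\ker(\Lambda-\sigma)$ exactly when $(Z+\GG)\xi=0$.

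Let $|\sigma-k|\le1/2$. Let $\Pi$ project onto the two coordinates of index $k$, where $Z$ equals $\zeta(\sigma)=(\sigma-k)/(\sigma+k)$. Let $D$ be diagonal, with entries $D_j=(\sigma+j)/(\sigma-j)$ for $j\ne k$ and $D_k=0$, in both components. For $j\ne k$ we have $|\sigma-j|\ge|k-j|/2$ and $j|k-j|\ge k/2$. Therefore $|D_j-1|\le8j^2/k$, and this also holds for $j=k$. Since $\Lambda_0^2\GG$ is bounded and $\|\Lambda_0^2\GG\Pi\|\le\sqrt k\,t_k$, we obtain
\begin{equation}\label{eq:weighted}
 \|(D-I)\GG\|\le C/k,\qquad \|(D-I)\GG\Pi\|\le8t_k/\sqrt k,\qquad
 \|\Pi\GG\|=\|\GG\Pi\|\le\sqrt k\,t_k.
\end{equation}
For large $k$, the operator $I+D\GG$ is thus invertible, with inverse $(I+\GG)^{-1}+O(1/k)$.

The rows of $(Z+\GG)\xi=0$ of index different from $k$ are equivalent to $(I+D\GG)\xi=\Pi\xi$. Since $\Pi D=0$, their solutions are the vectors $\xi=(I+D\GG)^{-1}\eta$, with $\eta=\Pi\xi$ arbitrary in $\operatorname{Ran}\Pi$. The two remaining rows become $(\zeta(\sigma)+W(\sigma))\eta=0$, where
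\begin{equation*}
 W(\sigma)=\Pi\GG(I+D\GG)^{-1}\Pi=\Pi\GG\Pi-\Pi\GG(I+D\GG)^{-1}D\GG\Pi.
\end{equation*}
This $2\times2$ matrix is continuous in $\sigma$. It is Hermitian because $\GG(I+D\GG)^{-1}=(I+\GG D)^{-1}\GG$. By \eqref{eq:weighted}, uniformly in $\sigma$,
\begin{equation*}
 W(\sigma)=W_0+O(t_k^2),\qquad W_0=\Pi\GG\Pi-\Pi\GG(I+\GG)^{-1}\GG\Pi.
\end{equation*}
The diagonal blocks of $(I+\GG)^{-1}$ are $(I-\overline GG)^{-1}$ and $(I-G\overline G)^{-1}$, and $\overline G=G^*$. Hence both diagonal entries of $W_0$ equal $-q_k$. Its off-diagonal entries have modulus $\vartheta_k=k|\beta_{kk}|+O(kt_k^2)$. The ordered eigenvalues of $-W(\sigma)$ are therefore continuous functions of the form
\begin{equation*}
 \lambda_\pm(\sigma)=q_k\pm\vartheta_k+O(t_k^2).
\end{equation*}
They are $O(\sqrt k\,t_k)=o(1/k)$, whereas $\zeta(k\pm1/2)$ have opposite signs and modulus at least $1/(4k+1)$. So each equation $\zeta(\sigma)=\lambda_\pm(\sigma)$ has a solution $\sigma^\pm$ in the interval. Both solutions are Steklov eigenvalues. If they coincide, then $\zeta+W$ vanishes there, and the eigenvalue is double. By (A), they are $\sigma_{2k-1}$ and $\sigma_{2k}$ in some order. Finally,
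\begin{equation*}
 \log(\sigma^\pm/k)=2\operatorname{artanh}\zeta(\sigma^\pm)=2q_k\pm2\vartheta_k+O(t_k^2),
\end{equation*}
since the cubic error is $O(k^{3/2}t_k^3)=O(t_k^2)$. Take the sum and the modulus of the difference.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:product}}\label{pf:product}
\begin{proof}
Let $P$ project onto the $2k$ coordinates of index at most $k$. Put $\GG_k=P\GG P$ and $V=(I-P)\GG P$. All determinants below are taken on $\operatorname{Ran}P$. Apply the min--max principle to the mean-zero test functions $(I+\GG)\xi$ with $\xi\in\operatorname{Ran}P$. The $j$th Ritz value is at least $\sigma_j$, so \eqref{eq:energy} gives
\begin{equation*}
 \sigma_1\cdots\sigma_{2k}\le
 \frac{\det(I-\GG_k^2-V^*V)}{\det\bigl(P(I+\GG)\Lambda_0^{-1}(I+\GG)P\bigr)}.
\end{equation*}
Since $\Lambda_0^{-1}\ge P\Lambda_0^{-1}P$, the denominator is at least $\det(I+\GG_k)^2/(k!)^2$. The spectrum of $\GG_k$ is symmetric about zero, so $\det(I+\GG_k)=\det(I-\GG_k)$. Consequently,
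\begin{equation*}
 \frac{\sigma_1\cdots\sigma_{2k}}{(k!)^2}\le\det(I-S),\qquad
 S=(I-\GG_k^2)^{-1/2}V^*V(I-\GG_k^2)^{-1/2}.
\end{equation*}
Here $0\le S<I$ because $\|\GG\|<1$. Thus $\log\det(I-S)\le-\operatorname{tr}S\le-\operatorname{tr}V^*V$. The last trace is the left-hand side of \eqref{eq:product}, which proves the inequality.

The equality amounts to $\sigma_1\cdots\sigma_{2k}/(k!)^2\to1$. The operators $A=(I-\GG)(I+\GG)^{-1}$ and $A_k=(I-\GG_k)(I+\GG_k)^{-1}$ are uniformly positive, and $\|A-A_k\|=O(k^{-3})$. By min--max, the eigenvalues of $\Lambda_0A_k$ are $\sigma_j(1+O(k^{-3}))$, uniformly in $j\ge1$. By (A), the first $2k$ of them are smaller than $k+1$ when $k$ is large. Since $\Lambda_0A_k=\Lambda_0$ on $\ker P$, they are the eigenvalues of its block on $\operatorname{Ran}P$. This block has determinant $(k!)^2$. Hence $\sigma_1\cdots\sigma_{2k}=(k!)^2(1+O(k^{-2}))$.
\end{proof}

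\section{Proofs of Section~\ref{sec:packets}}
\subsection{Proof of Lemma~\ref{lem:generic}}\label{pf:generic}
\begin{proof}
Each condition $a_n\ne0$ is open and dense. So is the condition $\operatorname{Im}(z_2\overline{z_3})\ne0$, as one sees by varying $a_4$ in $z_2=-a_3/a_2$ and $z_3=-(2a_4+a_2^2)/(2a_3)$.

Let $p\ge1$ be an integer and let $b$ be a finitely supported sequence on $\mathbb Z$ with entries in $\mathbb Q+i\mathbb Q$. Let $\mathscr O(b,p)$ consist of the maps $\Psi\in\mathscr W$ for which there is an even $N\ge p$ with
\begin{equation*}
 \operatorname{supp}b\subset(-N/2,N/2)\qquad\text{and}\qquad
 \sup_{n>N^{1/4}}n^p\,|a_n-\eps_Nb_{n-N}|<\eps_N^2.
\end{equation*}
This set is open. To see that it is dense, take any $\Psi$ and replace its coefficients of index $n>N^{1/4}$ by $\eps_Nb_{n-N}$. The new maps tend to $\Psi$ as $N\to\infty$, because $\eps_NN^s\to0$ for every $s$. Let $\mathscr R$ be the intersection of all the open dense sets just described.

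Fix $\Psi\in\mathscr R$ and $c\in C^\infty(\T)$, and write $\Psi'c=\sum d_rw^{-r}$. Choose sequences $b^{(p)}$ as above that tend to $d$ in the space of rapidly decreasing sequences. Let $N_p$ be an integer witnessing $\Psi\in\mathscr O(b^{(p)},p)$. For $N=N_p$ and $n>N^{1/4}$, we have
\begin{equation*}
 a_n=\eps_Nb^{(p)}_{n-N}+\eps_N^2\rho^{(p)}_n,\qquad|\rho_n^{(p)}|\le n^{-p}.
\end{equation*}
Put $\rho^{(p)}_n=0$ for smaller $n$. The sequence $\sup_p|b_r^{(p)}|$ is rapidly decreasing. So is $\sup_p|\rho_n^{(p)}|$: for a given $s$, the indices $p\ge s$ contribute at most $n^{-s}$, and each of the finitely many other sequences decreases rapidly. Bound both suprema by a nonincreasing envelope. Since $b^{(p)}_{n-N}=0$ for $n\ge3N/2$, we obtain \eqref{eq:packet} with $(M,L)=(N^{1/4},N/2)$. Moreover, $a_{N+r}/\eps_N\to d_r$. Any strictly increasing subsequence of $(N_p)$ serves as $\mathcal N$.
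\end{proof}

\subsection{Proof of Lemma~\ref{lem:columns}}\label{pf:columns}
\begin{proof}
Write $\eps=\eps_N$, and take $N\in\mathcal N$ large. For $f=\sum_{j,k\ge0}f_{jk}x^jy^k$, put
\begin{equation*}
 \|f\|_s=\sum_{j,k}(1+j+k)^s|f_{jk}|\qquad\text{and}\qquad
 |f|_k=\sum_j(1+j)^3|f_{jk}|.
\end{equation*}
Then $\|fg\|_s\le\|f\|_s\|g\|_s$, $|fg|_k\le\sum_l|f|_l|g|_{k-l}$, and $t_k=|B|_k$. A family that is bounded in every norm $\|\cdot\|_s$ satisfies $|f_{jk}|\le\omega(j+k)$ and $|f|_k\le\omega(k)$.

Split $a=a^\flat+a^\sharp$ into the parts with $n\le M$ and $n>M$, and correspondingly $H=H^\flat+H^\sharp$. Set
\begin{equation*}
 R=(1-H)^{-1},\qquad R^\flat=(1-H^\flat)^{-1},\qquad B^\flat=-\log(1-H^\flat).
\end{equation*}
Since $e^{n/M}\le e$ for $n\le M$, dominated convergence gives $H^\flat(e^{1/M}x,e^{1/M}y)\to H$ in every norm. Expanding the inverse and the logarithm about $1-H$ shows that the same dilates of $R^\flat$ and $B^\flat$ tend to $R$ and $B$ in every norm. Thus
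\begin{equation}\label{eq:low}
 R^\flat_{jk}\to R_{jk}\qquad\text{and}\qquad
 |R^\flat_{jk}|+|B^\flat_{jk}|\le\omega(j+k)\,e^{-(j+k)/M}.
\end{equation}
If $k\ge M^2/4$, then $k/M\ge\sqrt k/2$ and $N\le M^4\le16k^2$. Hence
\begin{equation}\label{eq:absorb}
 e^{-k/(32M)}\le\eps^2\exp\bigl(2\log^2(16k^2)-\sqrt k/64\bigr)\le\eps^2\omega(k)\qquad(k\ge M^2/4).
\end{equation}
In particular, $|B^\flat|_k\le\eps^2\omega(k)$ in this range.

Put $X=R^\flat H^\sharp$. By \eqref{eq:packet}, both $\|H^\sharp\|_s$ and $\|X\|_s$ are at most $C_s\eps N^{C_s}$. Since $1-H=(1-H^\flat)(1-X)$, we have
\begin{equation}\label{eq:expansion}
 B=B^\flat+X+\tfrac12X^2+Y,\qquad\|X^2\|_s=o(\eps),\qquad\|Y\|_s=o(\eps^2)\quad\text{for every }s.
\end{equation}
So $|X^2|_k\le\eps\,\omega(k)$ and $|Y|_k\le\eps^2\omega(k)$. Next, $|H^\sharp|_k\le\sum_{j\ge1}(1+j)^3|a^\sharp_{j+k}|$, which is a convolution with an envelope. Thus \eqref{eq:packet} gives
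\begin{equation}\label{eq:high}
 |H^\sharp|_k\le\eps\,\omega(k-N)\quad(k\ge0),\qquad
 |H^\sharp|_k\le\eps^2\omega(k-2N)\quad(k\ge2N-L).
\end{equation}
Convolving the first bound with \eqref{eq:low} yields $|X|_k\le\eps\,\omega(k-N)$. Since $\omega(k)\le\omega(k-N)$, the first assertion now follows from \eqref{eq:expansion}.

For the second, let $k\ge2N-L/2$. The bound on $X$ gives $|X^2|_k\le\eps^2\omega(k-2N)$, and the terms $B^\flat$ and $Y$ have already been estimated. It remains to treat $|X|_k\le\sum_l|R^\flat|_l|H^\sharp|_{k-l}$. By \eqref{eq:high}, the terms with $k-l\ge2N-L$ contribute at most $\eps^2\omega(k-2N)$. In the other terms $l>k-2N+L\ge k/32$, because $L\ge N/8$. By \eqref{eq:low} and \eqref{eq:absorb}, they contribute at most $Ce^{-k/(32M)}\|H^\sharp\|_0\le\eps^2\omega(k)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:limits}}\label{pf:limits}
\begin{proof}
We keep the preceding notation, with $(M,L)=(N^{1/2},N/8)$. For every $p$, the quotient $a^\sharp_{N+p}/\eps$ tends to $d_p$ and is bounded by $\omega(p)$. Together with \eqref{eq:low}, this justifies dominated convergence in all the sums below. In each case $j+k\ge N-O(1)$, so $B^\flat_{jk}=O(\eps^2)$. The linear term in \eqref{eq:expansion} is
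\begin{equation}\label{eq:linear}
 X_{jk}=\sum_{0\le i<j}\ \sum_{0\le l<k}R^\flat_{il}\,a^\sharp_{j+k-i-l}.
\end{equation}

If $j+k=N+r$ and $|j-k|\le1$, then \eqref{eq:expansion} and \eqref{eq:linear} give $\beta_{jk}/\eps\to\sum_{i,l\ge0}R_{il}d_{r-i-l}$. This equals $c_r$, because $R(w^{-1},w^{-1})=1/\Psi'(w)$ by \eqref{eq:psi}. We have proved \eqref{eq:first}.

Let $j+k=2N+r$ and $|j-k|\le1$. In \eqref{eq:linear}, the terms with $i+l\le L+r$ sum to $O(\eps^2)$ by the second bound in \eqref{eq:packet}. The others sum to $O(e^{-(L+r)/M})=O(\eps^2)$. Therefore $\beta_{jk}=\frac12(X^2)_{jk}+O(\eps^2)$, where $X^2=(R^\flat)^2(H^\sharp)^2$. For $j'\le j$ and $k'\le k$,
\begin{equation*}
 \bigl((H^\sharp)^2\bigr)_{j'k'}=\sum_n\nu(n,j',k')\,a_n^\sharp\,a^\sharp_{j'+k'-n},\qquad
 \nu(n,j',k')=\bigl(\min(n,j',k',j'+k'-n)-1\bigr)_+.
\end{equation*}
Indeed, $\nu$ counts the pairs $(i,l)$ with $i+l=n$, $1\le i<j'$ and $1\le l<k'$. We always have $\nu/N\le2$, and $\nu/N\to1$ when $n$, $j'$ and $k'$ are all $N+O(1)$. Hence
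\begin{equation*}
 \frac{(X^2)_{jk}}{N\eps^2}\to\sum_{i,l\ge0}(R^2)_{il}\,(d*d)_{r-i-l}=(c*c)_r,
\end{equation*}
which is \eqref{eq:second}.

Finally, fix $j$ and take $k=N+r$ in \eqref{eq:linear}. Then
\begin{equation*}
 \beta_{j,N+r}/\eps\to u_j:=\sum_{0\le i<j}\ \sum_{l\ge0}R_{il}\,d_{j+r-i-l}.
\end{equation*}
Since $R(0,y)=1$, we have $u_1=d_{r+1}$. The bound $t_{N+r}=O(\eps)$ controls the tails in $j$ uniformly, so \eqref{eq:edge} holds in $\ell^2$ with $U_j(r)=\sqrt j\,u_j$. To identify $u_j$, write $d_p=\frac1{2\pi i}\int_\T v^{p-1}\Psi'(v)c(v)\,dv$ as a distributional pairing. For $|w|>1$, summing a geometric series and using \eqref{eq:psi} gives
\begin{equation*}
 \sum_{j\ge1}u_jw^{-j}
 =\frac1{2\pi i}\int_\T\frac{R(w^{-1},v^{-1})}{w-v}\,\Psi'(v)\,v^rc(v)\,dv
 =\frac1{2\pi i}\int_\T\frac{\Psi'(v)}{\Psi(w)-\Psi(v)}\,v^rc(v)\,dv.
\end{equation*}
Differentiating $B(w^{-1},v^{-1})$ in $v$ shows that
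\begin{equation*}
 \frac{\Psi'(v)}{\Psi(w)-\Psi(v)}=\sum_{j\ge1}w^{-j}\Bigl(v^{j-1}-\sum_{k\ge1}k\beta_{jk}v^{-k-1}\Bigr).
\end{equation*}
All these series converge in $C^\infty(\T)$ as functions of $v$. Comparing coefficients of $w^{-j}$ proves \eqref{eq:U}.
\end{proof}

\section{Proofs of Section~\ref{sec:proof}}
\subsection{Proof of Lemma~\ref{lem:L2}}\label{pf:L2}
\begin{proof}
For smooth $c$, formula \eqref{eq:U} gives $\|U(r)\|^2\le C(1+|r|)$. Since $\wt Q=Q$, the same bound holds for $\wt U(r)$. Its first coordinate gives $|\wt d_r|\le C(1+|r|)^{1/2}$, and then $|\wt c_r|\le C(1+|r|)^{1/2}$ by \eqref{eq:profile}. As $\wt\beta_{jk}$ decreases rapidly, the vector with entries $\sqrt j\sum_kk\wt\beta_{jk}\wt c_{r-k}$ has norm at most $C(1+|r|)^{1/2}$. Returning to \eqref{eq:U}, we find
\begin{equation*}
 \sum_{j\ge1}j\,|\wt c_{r+j}|^2\le C(1+|r|).
\end{equation*}
Take $r=-2p$ with $p\ge1$, and keep the terms with $j\ge p$. This gives $\sum_{n\ge-p}|\wt c_n|^2\le3C$ for every $p$.
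\end{proof}

\subsection{Proof of Lemma~\ref{lem:odd}}\label{pf:odd}
\begin{proof}
Let $\|\cdot\|_{\mathcal A}$ be the sum of the moduli of the Fourier coefficients. For a given $n$, let $\mathcal I$ be the algebra of smooth functions on $\T$ that involve only the powers $w^{-p}$ with $p\ge n+1$. Consider
\begin{equation*}
 c=w^{1-n}\,\mathcal F_n\circ\Psi=w(1+\varphi),\qquad
 \varphi=\sum_{j\ge1}n\beta_{jn}w^{-n-j}\in\mathcal I.
\end{equation*}
Take $n$ so large that $\|\varphi\|_{\mathcal A}\le1/4$. We have $c_{-1}=1$ and $c_{n-1+j}=n\beta_{jn}$ for $j\ge1$, and the other coefficients vanish. So $U(n-1)=0$ by \eqref{eq:U}.

Let $\wt c$ be a matching profile. By Lemma~\ref{lem:L2}, we can write $\wt c=w(f_0+f_1)$, where $f_0,f_1\in L^2(\T)$ contain only even and only odd powers of $w$, respectively. The even part of $\wt c$ is $wf_1$. The second identity in \eqref{eq:match} therefore gives $f_1\in\mathcal I$ and $\|f_1\|_{\mathcal A}\le1/4$. The even part of $\wt c^{\,2}$ is $w^2(f_0^2+f_1^2)$. Comparing it with that of $w^2(1+2\varphi+\varphi^2)$, the third identity gives
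\begin{equation*}
 f_0^2+f_1^2=\tau^2+\psi_0,\qquad|\tau|=1,\qquad\psi_0\in\mathcal I,\qquad\|\psi_0\|_{\mathcal A}\le9/16.
\end{equation*}
Thus $f_0^2=\tau^2(1+\psi)$, with $\psi\in\mathcal I$ and $\|\psi\|_{\mathcal A}\le5/8$. The binomial series defines a smooth nonvanishing function $\sqrt{1+\psi}\in1+\mathcal I$.

The quotient $\chi=f_0/(\tau\sqrt{1+\psi})$ equals $\pm1$ almost everywhere. Its Fourier coefficients of negative order decrease rapidly, since this holds for $f_0$ and is preserved under multiplication by a smooth function. As $\chi$ is real, those of positive order decrease rapidly too. Hence $\chi$ is smooth, and therefore constant. Changing the sign of $\tau$ if necessary, we obtain $\wt c\in\tau w(1+\mathcal I)$. In other words, $\wt c_{-1}=\tau$, and $\wt c_r=0$ for every other $r\le n-1$.

Since $\wt U(n-1)=0$, formula \eqref{eq:U} now gives $\wt c_{n-1+j}=\tau n\wt\beta_{jn}$ for $j\ge1$. With $j=n+1$ the index is even, and \eqref{eq:match} yields
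\begin{equation*}
 n|\wt\beta_{n+1,n}|=|\wt c_{2n}|=|c_{2n}|=n|\beta_{n+1,n}|.
\end{equation*}
This proves the first assertion.

Now let $c$ be any smooth profile and $\wt c$ a matching one. For even $r$, \eqref{eq:all} is part of \eqref{eq:match}. For odd $r$, the entries in \eqref{eq:first} and \eqref{eq:second} have $|j-k|=1$, so their moduli agree for the two maps. Passing to the limit along the common set $\mathcal N$ gives \eqref{eq:all}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:phases}}\label{pf:phases}
\begin{proof}
For $\lambda\in\mathbb C$, take $c=\Psi+\lambda$. Then $c_{-1}=1$, $c_0=\lambda$, $c_j=\beta_{j1}$ for $j\ge1$, and $c_r=0$ for $r\le-2$. In particular, $U(0)=0$. By \eqref{eq:all}, a matching profile has $|\wt c_{-1}|=1$ and $\wt c_r=0$ for $r\le-2$. Since $\wt U(0)=0$, it also has $\wt c_j=\wt c_{-1}\wt\beta_{j1}$ for $j\ge1$. Hence $\wt c=\wt c_{-1}(\wt\Psi+\wt\lambda)$ for some $\wt\lambda\in\mathbb C$.

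The first identity in \eqref{eq:all} gives $|\wt\lambda|=|\lambda|$ and $|\wt a_n|=|a_n|\ne0$. The points $\wt z_n$ are therefore defined. By \eqref{eq:z},
\begin{equation*}
 (\Psi+\lambda)^2=w^2+2\lambda w+(2a_2+\lambda^2)+\sum_{n\ge2}2a_n(\lambda-z_n)w^{1-n},
\end{equation*}
and likewise with tildes. Using the second identity in \eqref{eq:all}, we conclude that for every $\lambda$ there is a $\wt\lambda$ with
\begin{equation}\label{eq:distances}
 |\wt\lambda|=|\lambda|,\qquad|\wt\lambda-\wt z_n|=|\lambda-z_n|\quad(n\ge2),\qquad
 |2\wt a_2+\wt\lambda^2|=|2a_2+\lambda^2|.
\end{equation}
The choice $\lambda=z_p$ forces $\wt\lambda=\wt z_p$. Thus $|\wt z_p|=|z_p|$ and $|\wt z_p-\wt z_n|=|z_p-z_n|$ for all $p$ and $n$, and a linear isometry of the plane sends every $\wt z_n$ to $z_n$.

Rotating $\wt\Psi$ by $\tau$ replaces $\wt a_n$ by $\tau^n\wt a_n$ and $\wt z_n$ by $\tau\wt z_n$. Reflecting it conjugates both sequences. These operations preserve \eqref{eq:distances}, with $\wt\lambda$ rotated or conjugated accordingly. We may therefore assume that $\wt z_n=z_n$ for all $n$. Since $0,z_2,z_3$ are not collinear, \eqref{eq:distances} now forces $\wt\lambda=\lambda$. Choosing $\lambda^2=-2a_2$ gives $\wt a_2=a_2$. Finally, \eqref{eq:z} expresses $a_{n+1}$ in terms of $z_n$ and $a_2,\dots,a_n$. By induction, $\wt a_n=a_n$ for all $n$.
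\end{proof}

\end{document}
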